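\documentclass[reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Mot}{Mot}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\gys}{\mathrm{gys}}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Ll}{\mathcal L}
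\newcommand{\Yy}{\mathcal Y}

\begin{document}

\title{Tate classes on moduli of shtukas\\ and motivic Langlands parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Tate class on a product of generic fibers of projective moduli spaces of $D$-shtukas is motivated in the sense of Andr\'e. For these varieties, the Tate conjecture is therefore a consequence of the standard conjecture of Lefschetz type. The main step is the construction of a canonical, fully faithful tensor functor from representations of the Langlands group of a global function field, modulo its center, to Andr\'e's motives. It attaches a motive with values in the adjoint dual group to each stable cuspidal Langlands parameter of a split semisimple group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motives and the Langlands group}
Let $X$ be a smooth projective geometrically connected curve over $k=\mathbf F_q$, with function field $F$. The work of Drinfeld, L.~Lafforgue \cite{LLaf02} and V.~Lafforgue \cite{VLaf} attaches $\ell$-adic Galois representations to cusp forms over $F$. These are expected to come from motives, in a way that respects tensor products and all linear relations between the representations. This expectation is a principal motivation for the motivic Satake equivalences of Richarz--Scholbach \cite{RS} and Cass--van den Hove--Scholbach \cite{CvdHS}. Those results provide motives on moduli of shtukas. To obtain enough \emph{morphisms} between such motives, one has so far assumed the Tate conjecture, as in \cite[\S12.2]{VLaf}.

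This paper constructs such morphisms as motivated cycles. These are the cohomology classes obtained from algebraic cycles by also allowing the inverses of the hard Lefschetz isomorphisms \cite{And96}. Let $\Mot(F)$ be the resulting category of motives, with coefficients in $\Lambda=\overline{\mathbf Q}_\ell$. Let $\Ll$ be the pro-semisimple completion of $\Gal(\overline F/F)$, which plays the role of the Langlands group \cite{Dri}, and let $Z$ be its center.

\begin{theorem}[\S\ref{sec:equivalence}]\label{thm:A}
There is a canonical full tensor subcategory $\Aa\subset\Mot(F)$ on which $\ell$-adic realization is an equivalence of symmetric monoidal categories
\[
\Aa\cong\Rep(\Ll/Z).
\]
Every Tate class in an object of $\Aa$ is motivated.
\end{theorem}

We write $\Phi\colon\Rep(\Ll/Z)\to\Mot(F)$ for the inverse functor. L.~Lafforgue's theorem shows that each irreducible representation of $\Ll$ occurs, up to a twist, in the cohomology of some variety. Theorem~\ref{thm:A} adds the tensor structure and the morphisms. This is what is needed for groups other than $\GL_n$.

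\begin{corollary}[\S\ref{sec:equivalence}]\label{cor:A}
Let $G$ be a split semisimple group. Let $\sigma\colon\Gal(\overline F/F)\to\hat G(\Lambda)$ be a parameter attached to a cusp form by \cite{VLaf}, and assume that $\sigma$ is stable, i.e., that its centralizer is the center of $\hat G$. Then there is a tensor functor $\Rep(\hat G_{\mathrm{adj}})\to\Aa$ with realization $W\mapsto W\circ\sigma$. It is unique up to a unique isomorphism inducing the identity on realizations.
\end{corollary}

If $G$ is simply connected, for instance of type $E_8$, then $\hat G=\hat G_{\mathrm{adj}}$ and the whole parameter is motivic.

\subsection{Application: Tate classes on moduli of shtukas}
For a central division algebra $D$ over $F$, consider the moduli space of $D$-shtukas with $r$ simple poles and $r$ simple zeros (\S\ref{sec:shtukas}). It is smooth and projective over an open subset of $X^{2r}$ if $D$ is sufficiently ramified and the level is large. Given a nonempty finite set $J$ and any map $\{1,\dots,2r\}\to J$, its \emph{generic fiber over $X^J$} is its pullback to the generic point of $X^J$. Thus legs may coincide.

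\begin{theorem}[\S\ref{sec:final}]\label{thm:B}
Let $Y$ be a finite product, over the function field of $X^J$, of generic fibers of projective moduli spaces of $D$-shtukas. The algebra $D$, its degree, the level and the number of legs may vary with the factor. Then every Tate class on $Y$ is motivated. If $J$ is a singleton, then $h^{2j}(Y)(j)\cong\Phi(H^{2j}(Y)(j))$ for all $j$.
\end{theorem}

\begin{corollary}\label{cor:B}
The standard conjecture of Lefschetz type in characteristic $p$ implies the Tate conjecture for all such $Y$, in all codimensions. It also implies that Theorem~\ref{thm:A} and Corollary~\ref{cor:A} hold for Grothendieck's homological motives with coefficients in $\Lambda$.
\end{corollary}

Theorem~\ref{thm:B} covers the entire cohomology, including the non-tempered part, and makes no assumption on monodromy. The classes in question include those coming from the Jacquet--Langlands correspondence and from the factorization over the legs. They also include the classes which appear when one parameter is a functorial transfer of others, or has finite or exceptional monodromy.

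The model for this statement is Andr\'e's work on abelian varieties \cite{And96,And06b}; see \cite{Mil} for recent progress in that case. Logan--Weinstein \cite{LW} study Tate classes relating rank two shtukas to elliptic curves, and prove their algebraicity in examples. For Shimura varieties, Xiao--Zhu \cite{XZ} treat Tate classes on special fibers under a genericity condition, and Ichino--Prasanna \cite{IP} realize a Jacquet--Langlands correspondence by absolute Hodge classes. The preprint \cite{Sun} announces the full Tate conjecture in characteristic $p$. Its Proposition~3.12 appears to give the required effectivity only after $\ell$-completion, so we regard the conjecture as open and make no use of that preprint.

\subsection{Future directions}
We do not prove that our classes are algebraic; this is why Corollary~\ref{cor:B} is conditional. The prime $\ell$ is fixed throughout, so we make no claim on independence of $\ell$, for which see \cite{Dri,GLR}. It also remains to lift $\Phi$ from $\Ll/Z$ to $\Ll$, and to extend Theorem~\ref{thm:B} to the singular, non-proper stacks of $G$-shtukas. The intersection motives supplied by \cite{RS,CvdHS} should enter there. They are not needed for the smooth spaces considered here.

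\subsection{Outline}
In Section~\ref{sec:motivated} we show that the projection onto monodromy invariants is motivated in characteristic $p$, and deduce a similar statement for parallel transport. In Section~\ref{sec:tannaka} we use this to turn the algebra spanned by a Galois representation into a motive. The Frobenius endomorphisms of its closed fibers supply many motivated tensors. A rigidity theorem of Drinfeld and a closed orbit criterion of Luna then give all Tate classes. In Section~\ref{sec:sht} we generate the cohomology of shtukas from V.~Lafforgue's creation cycles, by moving the legs and applying Lefschetz operators.

\section{Motivated cycles}\label{sec:motivated}

\begin{notation}
We fix a prime $\ell\ne p=\operatorname{char}k$. The letter $\Omega$ denotes an algebraically closed field containing $k$, and $H^*(Y)$ denotes geometric \'etale cohomology with coefficients in $\Lambda$. Over a finitely generated field, a \emph{Tate class} is a vector fixed by an open subgroup of the Galois group. We put $\Gamma=\Gal(\overline F/F)$ and write $\Gamma^{\mathrm{geo}}$ for its geometric subgroup. Frobenius elements are geometric. Reductive and semisimple groups need not be connected, except for $G$ and $\hat G$.
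\end{notation}

\subsection{Recollections}
Let $Y$ be smooth and projective over $\Omega$. By hard Lefschetz \cite[4.1.1]{Del}, an ample class $\eta$ is part of a unique $\mathfrak{sl}_2$-triple $(\eta,h,\eta^\vee)$ on $H^*(Y)$ in which $h$ is the centered degree.

\begin{definition}
The \emph{motivated classes} form the smallest collection of $\Lambda$-subspaces of the groups $H^{2j}(Y)(j)$ that contains the algebraic classes and the correspondences $\eta^\vee$, and is stable under cup product, pullback and pushforward.
\end{definition}

These are the $\Lambda$-linear combinations of Andr\'e's motivated cycles \cite[\S2]{And96}. The standard conjecture of Lefschetz type says that each $\eta^\vee$ is algebraic, so it makes all motivated classes algebraic. This reduces Corollary~\ref{cor:B} to the other statements of the introduction.

Motivated classes are preserved by automorphisms of $\Omega$. By spreading out and specializing, they do not change when $\Omega$ is enlarged. Over a finitely generated field they are Tate classes. The K\"unneth projectors are motivated, being polynomials in $[\eta,\eta^\vee]$.

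For a field $K\supset k$, let $\Mot(K)$ be the pseudo-abelian rigid tensor category built from smooth projective $K$-varieties and Galois-invariant motivated correspondences over $\overline K$, with the usual sign change in the commutativity constraint. Realization is a faithful tensor functor, and we use the same symbol for a motive and its realization. A \emph{motivated map} is a morphism over the algebraic closure. A motive is \emph{self-dual} if it is isomorphic to its dual. For example, the image of a motivated projector on $\End(M)=M^\vee\otimes M$ is self-dual if the projector is self-adjoint for the trace form.

In characteristic $p$, realization is not known to be conservative on $\Mot(K)$. We use the following substitute.

\begin{lemma}\label{lem:CH}
If $f\colon M\to N$ and $f'\colon N\to M$ are motivated and bijective, then $f^{-1}$ is motivated. In particular, a motivated perfect pairing on a self-dual motive has a motivated inverse.
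\end{lemma}

\begin{proof}
By Cayley--Hamilton, $(f'f)^{-1}$ is a polynomial in $f'f$.
\end{proof}

\begin{lemma}\label{lem:commutant}
Let $E$ be a self-dual motive with a motivated multiplication making its realization a semisimple algebra. Let $M,N$ be $E$-modules with motivated action maps. Then the projector
\[
p_E\colon\Hom(M,N)\to\Hom_E(M,N)
\]
given by the normalized partial trace over the simple $E$-modules is motivated. It is adjoint, for the trace pairing, to the corresponding projector on $\Hom(N,M)$.
\end{lemma}

\begin{proof}
The trace form of the regular representation of $E$ is motivated and perfect. Its inverse $\sum a_i\otimes b_i$ is motivated by Lemma~\ref{lem:CH}. A computation with matrix units gives $p_E(\varphi)=\sum a_i\varphi b_i$. The last claim holds because $\sum a_i\otimes b_i$ is symmetric.
\end{proof}

\subsection{The fixed part}
The deformation principle for motivated cycles is due to Andr\'e \cite{And96,And06a}. We give a proof of the precise form we need. The first lemma replaces the semisimplicity used in characteristic zero; compare \cite{dCM}.

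\begin{lemma}\label{lem:xi}
Let $g\colon W\to\overline C$ be a surjection from a smooth connected projective $\Omega$-variety to a smooth projective curve. Let $\xi$ be cup product with the class of a fiber. There is a motivated correspondence $u$ on $W$, of degree $-2$, such that $\xi u\xi=\xi$.
\end{lemma}

\begin{proof}
Let $\eta$ be ample on $W$. We use the decomposition and relative hard Lefschetz theorems \cite[5.3.8, 5.4.5, 5.4.10]{BBD}, which hold over $\Omega$ by spreading out. Choose an isomorphism $Rg_*\Lambda[\dim W]\cong\bigoplus_jP^j[-j]$ with $P^j$ semisimple perverse. Then $H^*(W)$ is the sum of the spaces $H^{a,j}=H^a(\overline C,P^j)$, with $a\in\{-1,0,1\}$.

The operator $\xi$ has bidegree $(2,0)$. It maps $H^{-1,j}$ isomorphically to $H^{1,j}$, as only constant summands contribute to these spaces. Perverse sheaves have no negative extensions, so $\eta=\eta_0+\eta_1+\eta_2$ with $\eta_b$ of bidegree $(b,2-b)$. The operator $\eta_0$ commutes with $\xi$ and satisfies hard Lefschetz for the index $j$. Thus $\xi$ and $\eta_0$ belong to commuting $\mathfrak{sl}_2$-triples, and $\xi+\eta_0$ is a Lefschetz operator with dual $\xi^\vee+\eta_0^\vee$.

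Let $D_s$ act on $H^{a,j}$ by $s^a$, and put $t=s^{-2}$. Then
\[
D_s(\eta+t\xi)D_s^{-1}=\xi+\eta_0+s\eta_1+s^2\eta_2.
\]
Passing to the dual is a regular map on the open set of Lefschetz operators. Hence
\[
D_s(\eta+t\xi)^\vee D_s^{-1}=\xi^\vee+\eta_0^\vee+O(s).
\]
Multiply by $\xi$ on both sides. Only the component from $a=1$ to $a=-1$ survives, and conjugation by $D_s$ scales it by $t$. Since $\xi\xi^\vee\xi=\xi$ and $\xi\eta_0^\vee\xi=0$, we get
\[
t\,\xi(\eta+t\xi)^\vee\xi=\xi+O(s).
\]
So the coefficient $u$ of $t^{-1}$ in the Laurent expansion of $(\eta+t\xi)^\vee$ at $t=\infty$ satisfies $\xi u\xi=\xi$. This rational function of $t$ has motivated values at all positive integers, because $\eta+t\xi$ is then ample. Therefore all its Laurent coefficients are motivated.
\end{proof}

Let $C$ be a smooth connected curve over $\Omega$. By a \emph{motive over $C$} we mean a Tate twist of the cohomology of a smooth projective family, cut out by a flat motivated projector. Its monodromy is semisimple \cite[3.4.13]{Del}.

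\begin{proposition}\label{prop:fixed}
Let $M$ be a motive over $C$, and $s,t\in C(\Omega)$. The composite
\[
M_s\longrightarrow M_s^{\pi_1(C,s)}=M_t^{\pi_1(C,t)}\subset M_t,
\]
in which the first map is the equivariant projection, is motivated.
\end{proposition}

\begin{proof}
We may assume that $M$ is the cohomology of $\Yy\to C$, with $\Yy$ connected. By \cite[Theorem 4.1]{dJ}, there are $g\colon W\to\overline C$ as in Lemma~\ref{lem:xi} and an alteration $a\colon W_C\to\Yy$ over $C$. Omitting twists, consider
\begin{align*}
r_t&\colon H^*(W)\to H^*(W_C)\xrightarrow{a_*}H^*(\Yy)\to H^*(\Yy_t),\\
j_s&\colon H^*(\Yy_s)\to H_c^{*+2}(\Yy)\xrightarrow{a^*}H_c^{*+2}(W_C)\to H^{*+2}(W).
\end{align*}
These are algebraic correspondences, obtained by restricting the graph of $a$ from $W\times\Yy$ to $W\times\Yy_t$ and $W\times\Yy_s$. We claim that $r_tuj_s$ is $\deg(a)$ times the map in the statement.

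The map $r_t$ factors through the global sections of $M$, and $j_s$ is the transpose of $r_s$. It thus suffices to treat $s,t$ in the open set where $K=Rg_*\Lambda$ is lisse. There $r_t=a_*\res_t$ and $j_s=\gys_s\,a^*$, where $\res_t\colon H^*(\overline C,K)\to K_t$ is restriction and $\gys_s$ is the Gysin map.

Write $K=K'\oplus K''$, where $K'$ collects the constant summands. Then $K'_s$ is the space of monodromy invariants in $K_s$. A nonconstant simple perverse sheaf on $\overline C$ has cohomology only in degree $0$, and its generic stalk lies in degree $-1$. Hence $\res$, $\gys$ and $\xi$ vanish on $K''$. On $K'$, the map $\res_t$ is surjective with kernel $\ker\xi$, and $\gys_s\res_s=\xi$. For $b\in H^*(W)$ we have $u\xi b-b\in\ker\xi$, so
\[
\res_t\,u\,\gys_s(\res_sb)=\res_tb.
\]
Thus $\res_t\,u\,\gys_s$ is the projection onto the invariants. The claim follows from $a_*a^*=\deg(a)$.
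\end{proof}

\begin{corollary}\label{cor:deform}
In a smooth projective family over a smooth connected $\Omega$-variety, a flat class that is motivated at one geometric point is motivated at all of them.
\end{corollary}

\begin{proof}
Enlarge $\Omega$ so that two given points are rational, join them by a smooth connected curve, and apply Proposition~\ref{prop:fixed}.
\end{proof}

\subsection{Parallel transport}
For an \'etale path $\delta$ from $s$ to $t$, let $\delta_M\colon M_s\to M_t$ be the parallel transport. It is rarely motivated, but the rule deriving it from the transport on another motive is.

\begin{proposition}\label{prop:transport}
Let $M,N$ be motives over $C$ such that every irreducible constituent of the local system $N$ occurs in $M$. There is a motivated map
\[
\theta\colon\Hom(M_s,M_t)\to\Hom(N_s,N_t)
\]
with $\theta(\delta_M\upsilon)=\delta_N$ for every path $\delta$ and every unipotent $\upsilon\in\End(M_s)$ commuting with monodromy.
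\end{proposition}

\begin{proof}
For a motive $P$ over $C$, let $E_P$ be the endomorphism algebra of its local system. By Proposition~\ref{prop:fixed}, it is a self-dual motive acting on $P_s$ and $P_t$ by motivated maps. By Lemma~\ref{lem:commutant}, $T_P(s,t)=\Hom_{E_P}(P_s,P_t)$ is a motive with dual $T_P(t,s)$. By the double commutant theorem, it is the span of the $\delta_P$.

Our hypothesis says that the projection $T_{M\oplus N}(s,t)\to T_M(s,t)$ is bijective. The transpose of the projection for $(t,s)$ is a motivated bijection in the other direction. By Lemma~\ref{lem:CH}, the projection has a motivated inverse. Define $\theta$ as
\[
\Hom(M_s,M_t)\xrightarrow{p_{E_M}}T_M(s,t)\cong T_{M\oplus N}(s,t)\to\Hom(N_s,N_t).
\]
A unipotent matrix has normalized trace $1$, so $p_{E_M}(\delta_M\upsilon)=\delta_M$.
\end{proof}

\section{Tannakian reconstruction}\label{sec:tannaka}

\subsection{The Langlands group}
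Representations of $\Gamma$ are continuous and almost everywhere unramified. We call one \emph{normalized} if it is irreducible with determinant of finite order. Then $\Rep(\Ll)$ is the category of finite sums of normalized representations \cite{Dri}. For such a sum $\rho$, let $Q_\rho$ be the Zariski closure of $\rho(\Gamma)$. We use four known facts.

\begin{enumerate}
\item[(L1)] Every irreducible representation is the twist of a normalized one by a character of $\Gal(\overline k/k)$. The group $Q_\rho$ is semisimple, and the closure of $\rho(\Gamma^{\mathrm{geo}})$ contains $Q_\rho^\circ$ \cite[\S1.3]{Del}.
\item[(L2)] Every normalized representation has such a twist which is a subquotient of $H^*(Y)$, for some smooth projective $F$-variety $Y$. This is the usual consequence of \cite[Chapters VI, VII]{LLaf02}: one fixes one of the two legs at a closed point and applies \cite{dJ}.
\item[(L3)] The group $\Ll^\circ$ is simply connected \cite[\S3]{Dri}. Hence every $\rho$ is contained in some $\rho'$ for which $Q_{\rho'}^\circ$ is simply connected. To find $\rho'$, divide $\Ll$ by the simple factors of $\Ll^\circ$ acting trivially in $\rho$, and add a representation faithful on the remaining ones.
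\item[(L4)] Let $Q$ be semisimple, with $Q^\circ$ a product of almost simple groups. An automorphism of $Q$ fixing all $Q^\circ$-conjugation-invariant regular functions is conjugation by an element of $Q^\circ$. This is Drinfeld's rigidity theorem \cite[\S2; see also \S1.10]{Dri}.
\end{enumerate}

\subsection{Monodromy motives}
An object of $\Mot(F)$ spreads out over a dense open $U\subset X$, so it has fibers at almost all closed points. We apply Section~\ref{sec:motivated} to the curve $U_{\overline F}$, whose rational points include both the geometric generic point and the geometric closed points of $U$.

\begin{definition}\label{def:mono}
Let $\tau$ be normalized. A \emph{monodromy motive} for $\tau$ is an object $B\in\Mot(F)$, with a $\Gamma$-equivariant identification of its realization with $\End(\tau)$, such that:
\begin{enumerate}
\item[(a)] all $\PGL(\tau)$-equivariant linear maps between tensor powers of $B$ are motivated;
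\item[(b)] for almost all closed points $x$, the element $\tau(\Fr_x)$ is a motivated class in the fiber $B_x$.
\end{enumerate}
\end{definition}

Let $V\in\Mot(F)$. Since $V$ is geometrically semisimple, we can write
\begin{equation}\label{eq:V}
V=\bigoplus_\tau\tau\otimes N_\tau,
\end{equation}
where the $\tau$ are distinct irreducible representations of $\Gamma$ and the $N_\tau\neq0$ are unipotent representations of $\Gal(\overline k/k)$ \cite[5.3.9]{BBD}. Put $B(V)=\prod_\tau\End(\tau)\subset\End(V)$.

\begin{proposition}\label{prop:mono}
Each factor of $B(V)$ is a direct summand of $\End(V)$ in $\Mot(F)$, and is a monodromy motive for any normalized twist of $\tau$. In particular, by (L2), every normalized representation has a monodromy motive.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:fixed}, $E=\End(V)^{\Gamma^{\mathrm{geo}}}$ is a summand of both $\End(V)$ and $\End(V_x)$. Let $\varphi$ be the action on $E$ of the Frobenius of $k$. The operator $\Fr_x$ on $V_x$ is motivated, since it is induced by the Frobenius morphism of the fiber. Conjugation by it induces $\varphi^{\deg x}$ on $E$. The degrees of the closed points of $U$ generate $\mathbf Z$, so $\varphi$ is motivated.

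The generalized $1$-eigenspace of $\varphi$ is therefore a summand, cut out by a self-adjoint projector. By \eqref{eq:V}, it is the semisimple algebra $E_1=\prod\End(N_\tau)$, whose commutant is $B(V)$. By Lemma~\ref{lem:commutant}, $B(V)$ is a self-dual summand of $\End(V)$, and
\begin{equation}\label{eq:frob}
p_{E_1}(\Fr_x)=(\tau(\Fr_x))_\tau
\end{equation}
is motivated in $B(V)_x$.

Let $e_\tau$ be the central idempotents of $B(V)$. Applying $p_{B(V)}$ to \eqref{eq:frob} gives the motivated class
\[
\sum_\tau\frac{\tr\tau(\Fr_x)}{\dim\tau}\,e_\tau.
\]
This class is flat, so it is also motivated at the generic point. By Chebotarev's theorem and the linear independence of characters, these classes span the center of $B(V)$. Thus each $e_\tau$ is motivated, and $\End(\tau)$ is a self-dual summand. All projectors used are $\Gamma$-equivariant.

Property (b) follows from \eqref{eq:frob}. Multiplication and trace on $\End(\tau)$ are motivated, and so is the inverse of the trace form by Lemma~\ref{lem:CH}. By Schur--Weyl duality, the invariant multilinear forms on $\End(\tau)$ are spanned by products of traces of monomials. This gives (a).
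\end{proof}

\subsection{Tate classes on monodromy motives}

\begin{theorem}\label{thm:key}
Let $B_1,\dots,B_s$ be monodromy motives for $\tau_1,\dots,\tau_s$, which need not be distinct. Then every Tate class in a tensor power of $B=\bigoplus B_i$ is motivated.
\end{theorem}

\begin{proof}
Let $\rho=\bigoplus\tau_i$, and regard $Q=Q_\rho$ as a closed subvariety of the algebra $B=\prod\End(\tau_i)$. By (L3) and Proposition~\ref{prop:mono}, we may add further $B_i$ and assume that $Q^\circ$ is simply connected. The Tate classes in $B^{\otimes a}$ are the $Q^\circ$-invariants.

The group $\mathbf G=\prod\PGL(\tau_i)$ acts faithfully on $B$ by algebra automorphisms. By Definition~\ref{def:mono}(a), all $\mathbf G$-equivariant maps between tensor powers of $B$ are motivated. Let $R\subset\mathbf G$ be the image of $Q^\circ$. Let $R'\subset\mathbf G$ be the subgroup fixing all motivated classes in all $B^{\otimes a}$. Then $R\subset R'$.

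\smallskip
\emph{First step: $R'$ normalizes $R$.}
By (L1), some connected finite \'etale cover $U'$ of $U_{\overline k}$ has monodromy group exactly $Q^\circ$. Proposition~\ref{prop:fixed}, applied on $U'$, shows that the projector $p_a$ of $B^{\otimes a}$ onto its $Q^\circ$-invariants is motivated. Under self-duality it is a motivated class in $B^{\otimes2a}$, so it commutes with $R'$. A reductive subgroup of $\mathbf G$ is the pointwise stabilizer of its invariant tensors. Hence $R'$ normalizes $R$.

\smallskip
\emph{Second step: $R'=R$.}
Let $\gamma\in\Gamma$ be a Frobenius element at a point $x$ where Definition~\ref{def:mono}(b) holds for all $B_i$. The class $p_a(\rho(\gamma)^{\otimes a})$ is flat on $U'$ and motivated at a point above $x$. By Corollary~\ref{cor:deform}, it is motivated in $B^{\otimes a}$. The elements $\rho(\gamma)$ are Zariski dense in $Q$, and the motivated classes form a linear subspace. Therefore $p_a(y^{\otimes a})$ is motivated for every $y\in Q$.

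Let $g\in R'$. We obtain
\[
p_a((gy)^{\otimes a})=g\,p_a(y^{\otimes a})=p_a(y^{\otimes a})\qquad(y\in Q,\ a\ge0).
\]
In other words, all $Q^\circ$-invariant polynomials on $B$ agree at $y$ and $gy$.

Suppose that $y$ is semisimple. Its $Q^\circ$-conjugacy class is closed \cite[Theorem 9.2]{Bor}. By the first step, $g$ maps this class onto that of $gy$, which is therefore closed too. Invariant polynomials separate closed orbits, so $gy$ is $Q^\circ$-conjugate to $y$. In characteristic zero, semisimple elements are dense in every component of a reductive group. It follows that $g$ preserves $Q$ and fixes all $Q^\circ$-invariant functions on it. By (L4), $g$ acts on $Q$ as conjugation by an element of $Q^\circ$. The image of $Q$ spans each $\End(\tau_i)$, so $g\in R$.

\smallskip
\emph{Third step: all $R$-invariants are motivated.}
This needs an argument, because we do not know that $\Mot(F)$ is semisimple. Choose finitely many motivated classes $v_j\in B^{\otimes a_j}$ with joint stabilizer $R'=R$. Adding their finitely many Galois conjugates, we may assume that $Q$ permutes them, through a finite permutation group $\Sigma$.

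Let $\mathbf G\times\Sigma$ act on $T=\bigoplus_jB^{\otimes a_j}$, with $\Sigma$ permuting the summands. The vector $v=(v_j)$ is fixed by the diagonal image of $Q$. This reductive subgroup has finite centralizer by Schur's lemma, so it has finite index in its normalizer. Luna's criterion \cite[\S3]{Luna} says that a vector fixed by such a subgroup has closed orbit. Hence $\mathbf Gv\cong\mathbf G/R$ is closed in $T$.

An $R$-invariant $w\in B^{\otimes a}$ defines an equivariant morphism $\mathbf Gv\to B^{\otimes a}$ sending $v$ to $w$. Since the orbit is closed and $\mathbf G$ is reductive, it extends to an equivariant polynomial map on $T$. Thus $w=\sum_ef_e(v^{\otimes e})$ for finitely many $\mathbf G$-equivariant linear maps $f_e\colon T^{\otimes e}\to B^{\otimes a}$. Both $v$ and the $f_e$ are motivated, so $w$ is motivated.
\end{proof}

\subsection{The equivalence}\label{sec:equivalence}
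Let $\Aa\subset\Mot(F)$ be the full subcategory generated by all monodromy motives under sums, tensor products and direct summands. It involves no choices, and it is stable under duals.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Theorem~\ref{thm:key}, all Tate classes in objects of $\Aa$ are motivated. Applied to $M^\vee\otimes N$, this shows that realization is fully faithful on $\Aa$. An element of $\Ll$ acts trivially on every $\End(\tau)$ exactly when it is scalar in every irreducible representation, i.e., when it is central. So the $\End(\tau)$ form a faithful family of self-dual representations of the pro-reductive group $\Ll/Z$. They therefore generate $\Rep(\Ll/Z)$ under sums, tensor products and summands. Each of them is realized in $\Aa$ by Proposition~\ref{prop:mono}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:A}]
The Zariski closure $Q$ of $\sigma(\Gamma)$ is reductive \cite{VLaf}. Its geometric subgroup is semisimple \cite[1.3.9]{Del}, with commutative quotient. Hence the radical of $Q^\circ$ is central in $Q$, and so it is trivial by stability. Thus $\sigma$ extends to $\Ll\to\hat G$. The image of $Z$ centralizes $\sigma$, so we obtain a homomorphism $\Ll/Z\to\hat G_{\mathrm{adj}}$. Existence and uniqueness now follow from Theorem~\ref{thm:A}.
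\end{proof}

\section{Moduli of shtukas}\label{sec:sht}

\subsection{Definitions and cohomology}\label{sec:shtukas}
We refer to \cite{LLaf97,Lau04,Ngo} for the following material. Let $D$ be a central division algebra over $F$ of degree $n\ge2$, and $\mathcal D$ a sheaf of maximal orders. Fix a finite subscheme $N\subset X$ and an idele $\mathbf a$ of nonzero degree. Let $U\subset X$ be the complement of $N$, the ramified places of $D$ and the divisor of $\mathbf a$. Put $I=\{1,\dots,2r\}$.

A \emph{$D$-shtuka} over a $k$-scheme $S$ consists of legs $x_i\in U(S)$, for $i\in I$, and a chain
\[
\Ee_0\hookrightarrow\Ee_1\hookleftarrow\Ee_2\hookrightarrow\cdots\hookleftarrow\Ee_{2r}\cong(\mathrm{id}_X\times\Fr_S)^*\Ee_0
\]
of locally free right $\mathcal D$-modules of rank one on $X\times S$, with compatible trivializations along $N$. The $i$-th cokernel is required to be locally free of rank $n$ on the graph of $x_i$. Let $\Sht\to U^I$ be the moduli stack, taken modulo $\mathbf a^{\mathbf Z}$. It is smooth of relative dimension $d=2r(n-1)$.

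We assume from now on that $\Sht\to U^I$ is a projective morphism of schemes. By Lau's criterion \cite[Theorem A]{Lau07}, this holds for large $N$ if
\[
\sum_v\{m\operatorname{inv}_v(D)\}>r\qquad\text{for all }0<m<n,
\]
where $\{\cdot\}$ is the fractional part.

Let $Y_\Delta$ be the fiber at the generic point of the diagonal $U\subset U^I$, and put $H=H^*(Y_\Delta)$. The Hecke algebra $\mathcal H$ of level $N$ acts on $H$ by algebraic correspondences. Over a dense open subset of $U^I$ there are partial Frobenius morphisms, one for each leg. They induce flat isomorphisms on cohomology over all of $U^I$, which are motivated by Corollary~\ref{cor:deform}. By Drinfeld's lemma they give an action of $\Gamma^I$ on $H$ by ring automorphisms, commuting with $\mathcal H$. The diagonal $\Gamma$ acts by the usual Galois action.

The space $\mathcal C$ of functions on the finite set $\mathrm{Bun}_{\mathcal D,N}(k)/\mathbf a^{\mathbf Z}$ is a sum of pairwise distinct simple $\mathcal H$-modules $\pi$, by multiplicity one \cite{BR}. By \cite{BR,MW,LLaf02}, the parameter of each $\pi$ has the form
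\[
\sigma_\pi=\bigoplus_{b=0}^{m-1}\tau\left(\tfrac{m-1}2-b\right),
\]
with $m\mid n$ and $\tau$ normalized. Here we have chosen a square root of $q$. Let $\tau_i$ be $\tau$ or $\tau^\vee$, according to the parity of $i$.

\begin{theorem}[L.~Lafforgue \cite{LLaf97} for $r=1$; Lau \cite{Lau04}, see also Ng\^o \cite{Ngo}]\label{thm:coh}
The composition factors of $H$ under $\mathcal H\times\Gamma^I$ are the modules
\[
S_{\pi,b}=\pi\boxtimes\mathop{\boxtimes}_{i\in I}\tau_i\left(\tfrac{m-n}2-b_i\right),\qquad \pi\subset\mathcal C,\quad b\in\{0,\dots,m-1\}^I,
\]
each occurring once. The factor $S_{\pi,b}$ lies in the even degree $d-2r(m-1)+2\sum b_i$.
\end{theorem}

The references compute the alternating sum of the cohomology groups. The statement for individual degrees follows because $H^j(Y_\Delta)$ is pure of weight $j$ and $\tau$ is pure of weight $0$.

\subsection{Two sources of algebraic cycles}
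The first source is the creation operator of \cite[\S5]{VLaf}.

\begin{lemma}\label{lem:creation}
There is an injective $\mathcal H$-linear map $\mathcal C\to H^d(d/2)$ whose image is spanned by algebraic classes.
\end{lemma}

\begin{proof}
On $Y_\Delta$ all legs coincide. Consider the closed subscheme where $\Ee_0=\Ee_2=\dots=\Ee_{2r}$. There $\Ee_0$ descends to $k$, and the $\Ee_{2j-1}$ are arbitrary elementary modifications of it. Over $\overline F$, this subscheme is thus a disjoint union of copies of $(\mathbf P^{n-1})^r$, indexed by $\mathrm{Bun}_{\mathcal D,N}(k)/\mathbf a^{\mathbf Z}$. The construction is compatible with the Hecke action, so cycle classes define an $\mathcal H$-linear map.

Frobenius has zero differential. The normal bundle of each copy can therefore be computed in the convolution variety of local modifications, where it is the cotangent bundle. Each copy has self-intersection $((-1)^{n-1}n)^r\ne0$, so the map is injective.
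\end{proof}

The second source is given by Chern classes. Let $t_i\in H^2(1)$ be the first Chern class of the $i$-th cokernel. Hecke correspondences preserve these bundles, so multiplication by $t_i$ commutes with $\mathcal H$. The $i$-th partial Frobenius multiplies $t_i$ by $q$ and fixes the other $t_j$. Thus multiplication by $t_i$ is a map of $\mathcal H\times\Gamma^I$-modules
\begin{equation}\label{eq:ti}
H\otimes\Lambda(-1)_i\to H,
\end{equation}
where the subscript indicates the factor of $\Gamma^I$ that acts.

\begin{lemma}\label{lem:ample}
Some integral linear combination $L$ of the $t_i$ is an ample class.
\end{lemma}

\begin{proof}
This is the usual proof of quasi-projectivity. Identify the quotient by $\mathbf a^{\mathbf Z}$ with a union of components, so that the $\Ee_j$ form bounded families. Choose a divisor $\Theta$ on $X$ such that all $\Ee_j(\Theta)$ are globally generated without $H^1$. Let $\lambda_j$ be the first Chern class of the bundle $H^0(X,\Ee_j(\Theta))$ on $Y_\Delta$. Then $\lambda_j-\lambda_{j-1}=\pm t_j$ and $\lambda_{2r}=q\lambda_0$. Hence each $\lambda_j$ is a rational combination of the $t_i$.

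It remains to see that $-\sum\lambda_j$ is ample, which we check on the finite \'etale cover of a large level $N'\supset N$. There the subspaces $H^0(\Ee_j(\Theta))\subset H^0(\mathcal D(\Theta)|_{N'})$ define a map to a product of Grassmannians. The Pl\"ucker class pulls back to $-\sum\lambda_j$.

For large $N'$, a homomorphism between bundles in fixed bounded families is zero if it vanishes along $N'$. Applied to the kernels of the evaluation maps, this shows that the subspaces determine the $\Ee_j$ with their level structures. For the same reason they determine the $\mathcal D$-actions and the maps in the chain. So the map to the Grassmannians is injective on points, hence finite.
\end{proof}

\subsection{Moving the legs}
Define a graded subspace $H'\subset H$ by letting $H'^{\,2j}(j)$ be the sum of the images of all motivated maps $A\to H^{2j}(j)$, for $A\in\Aa$. Recall that these maps are taken over $\overline F$. The space $H'$ contains all algebraic classes and is stable under all motivated correspondences, in particular under $\mathcal H$.

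\begin{proposition}\label{prop:legs}
The subspace $H'$ is stable under $\Gamma^I$.
\end{proposition}

\begin{proof}
Fix $i\in I$. By density, it suffices to treat an element $\gamma$ of the $i$-th factor that maps to $\Fr^e\in\Gal(\overline k/k)$, with $e\ge0$. By (L2), choose a smooth projective $F$-variety whose cohomology $V$ contains a twist of each $\tau$ and $\tau^\vee$ in Theorem~\ref{thm:coh}. Shrink $U$ so that it has good reduction.

Let $s$ be the geometric generic point of $U$, viewed as a point of $C=U_{\overline F}$, and let $t=\Fr^e(s)$. Embed $C$ in $U^I_{\overline F}$ by varying the $i$-th coordinate and keeping the others equal to $s$. The cohomology of $\Sht$ then gives a motive over $C$ with fiber $H_s=H$, all of whose geometric constituents occur in $V$.

By the construction in Drinfeld's lemma, there is a path $\delta$ from $s$ to $t$ such that $\gamma$ acts on $V$ and $H$ by
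\[
\gamma_V=\varphi_V\delta_V,\qquad\gamma_H=\varphi_H\delta_H.
\]
Here $\varphi_V\colon V_t\to V_s$ is pullback by the relative Frobenius, and $\varphi_H\colon H_t\to H_s$ is the $e$-th iterate of the $i$-th partial Frobenius. Both are motivated. So is $\varphi_V^{-1}$, which on each connected component is a multiple of the pushforward.

Let $\beta=(\tau(\gamma))_\tau\in B(V)$. By \eqref{eq:V}, we have $\beta=\gamma_V\upsilon$, where $\upsilon$ is unipotent and commutes with geometric monodromy. With $\theta$ as in Proposition~\ref{prop:transport}, the motivated map
\[
B(V)\to\End(H),\qquad y\mapsto\varphi_H\,\theta(\varphi_V^{-1}y),
\]
sends $\beta$ to $\gamma_H$. So for any motivated map $f\colon A\to H^{2j}(j)$, the space $\gamma_Hf(A)$ lies in the image of a motivated map $B(V)\otimes A\to H^{2j}(j)$. We conclude since $B(V)\in\Aa$ by Proposition~\ref{prop:mono}.
\end{proof}

\begin{proposition}\label{prop:all}
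We have $H'=H$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:legs}, $H'$ is an $\mathcal H\times\Gamma^I$-submodule. We must show that every $S_{\pi,b}$ is one of its composition factors. Fix $\pi$, and put $c=(m-1,\dots,m-1)$ and $w=2r(m-1)$. By Lemma~\ref{lem:creation}, some $S_{\pi,b_0}$ occurs in $H'$.

By \eqref{eq:ti}, a monomial $t^a$ in the $t_i$ is a module map up to twist. We say that it \emph{kills} $S_{\pi,b}$ if this factor occurs in its kernel. Suppose that it does not. Since $H$ is multiplicity free, if $S_{\pi,b}$ occurs in $H'$, then $S_{\pi,b+a}$ occurs in $t^aH'\subset H'$.

The only factors involving $\pi$ in degrees $d-w$ and $d+w$ are $S_{\pi,0}$ and $S_{\pi,c}$. By Lemma~\ref{lem:ample}, $L^w\colon H^{d-w}\to H^{d+w}(w)$ is an $\mathcal H$-linear isomorphism. Hence some monomial of degree $w$ does not kill $S_{\pi,0}$. In view of the twists in \eqref{eq:ti}, this monomial is $t^c$. As $t^c=t^{c-b}t^b$, we find for every $b$ that $t^b$ does not kill $S_{\pi,0}$ and that $t^{c-b}$ does not kill $S_{\pi,b}$.

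Applying $t^{c-b_0}$ shows that $S_{\pi,c}$ occurs in $H'$. The inverse of $L^w$ is motivated and $\mathcal H$-linear, so $\pi$ occurs in $H'^{\,d-w}$. That is, $S_{\pi,0}$ occurs in $H'$. Applying the $t^b$ gives all the other factors.
\end{proof}

\subsection{Tate classes}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
First let $J$ be a singleton, so that $Y$ is a product of varieties of the form $Y_\Delta$. Put $M=H^{2j}(Y)(j)$. By Proposition~\ref{prop:all} and the K\"unneth formula, there is a motivated surjection $A\to M$ with $A\in\Aa$. It is equivariant for an open subgroup of $\Gamma$, and all open subgroups act semisimply on $A$. So every Tate class in $M$ lifts to a Tate class in $A$, and is motivated by Theorem~\ref{thm:A}.

The same surjection shows that $M$ is a semisimple representation of $\Gamma$. By Theorem~\ref{thm:coh}, its constituents occur in tensor products of representations $\End(\tau)$. Thus $M\in\Rep(\Ll/Z)$. The preceding argument also applies to $\Phi(M)^\vee\otimes M$ and, by Poincar\'e duality, to $M^\vee\otimes\Phi(M)$. Hence the tautological isomorphism $\Phi(M)\cong M$ and its inverse are both motivated. This proves $h^{2j}(Y)(j)\cong\Phi(M)$.

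For general $J$, the variety $Y$ is the generic fiber of a smooth projective family over $U^J$, for some dense open $U\subset X$. A Tate class on $Y$ is fixed by an open subgroup of $\pi_1(U^J)$, so it extends to a flat class over a finite \'etale cover $S\to U^J$. Each component of $S_{\overline k}$ contains a geometric point above the generic point of the diagonal. At this point we obtain a Tate class on a product of varieties $Y_\Delta$, which is motivated by the first case. Corollary~\ref{cor:deform} shows that the original class is motivated.
\end{proof}

\end{document}
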